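\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\OO}{{\cal O}}
\newcommand{\BB}{{\cal B}}
\newcommand{\QQ}{{\cal Q}}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}

\title{A near-linear smoothed time algorithm for weighted matching,\\ with an application to stable sets in claw-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Maximum Weight Stable Set (MWSS) problem in a claw-free graph $G(V,E)$ was solved by Nobili and Sassano in $\OO(|V|^2\log|V|)$ time. The bottleneck of their algorithm is a weighted matching problem in a general graph, for which no near-linear algorithm is known. We show that a small random perturbation of the weights removes this bottleneck on every graph. We describe a deterministic primal-dual algorithm which always returns a maximum weight matching. If the graph has $m$ edges, and the weights are independent and lie in $[0,1]$ with densities at most $\phi$, its expected running time is $\OO(\phi\,m\log^3 m)$. If arbitrary positive real weights are subject to independent uniform relative errors of size at most $\sigma$, it is $\OO(\sigma^{-1}m\log^3 m)$. For the MWSS problem with perturbed node weights we obtain near-linear expected time in line graphs and in claw-free graphs of polylogarithmic degree. The matching step takes near-linear expected time in all claw-free graphs.

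\medskip\noindent
\textbf{Keywords} matching $\cdot$ claw-free graphs $\cdot$ stable set $\cdot$ smoothed analysis
\end{abstract}

\section{Introduction}

The \emph{Maximum Weight Matching problem} asks for a heaviest set of disjoint edges in an edge-weighted graph. It is the Maximum Weight Stable Set (MWSS) problem in a line graph. Its polynomial solvability, due to Edmonds \cite{Edm}, extends to all claw-free graphs \cite{Minty,Sbihi,NT}. Building on the decomposition of Faenza, Oriolo and Stauffer \cite{FOS}, Nobili and Sassano \cite{NS} solved the MWSS problem in a claw-free graph $G(V,E)$ in $\OO(|V|^2\log|V|)$ time. This is the cost of their last step, one weighted matching computation. Any substantial further progress must therefore come from weighted matching itself.

For a graph with $n$ nodes and $m$ edges, the classical bounds are $\OO(n(m+n\log n))$ for real weights \cite{Gabow} and $\OO(m\sqrt n\log(nW))$ for integer weights at most $W$ \cite{GT,DPS}. Linear or almost-linear algorithms exist if the graph is bipartite and the weights are integers \cite{Chen}, if the weights are all equal (\cite{OAI}, see also \cite{LLZ}), or if an approximate solution suffices \cite{DP}. None of them solves the exact weighted problem in a general graph. In this paper we solve that problem in near-linear time in the sense of smoothed analysis \cite{ST}.

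Adapting the model of Beier and V\"ocking \cite{BV}, we call a random variable \emph{$\phi$-smooth} if, for some $u>0$, it takes values in $[0,u]$ and has a density bounded by $\phi/u$. A uniform variable on $[0,u]$ is $1$-smooth. A positive number multiplied by a uniform factor from $[1-\sigma,1]$ is $\sigma^{-1}$-smooth. Arithmetic operations, comparisons and reading the binary exponent of a number have unit cost.

\begin{Theorem}\label{Main}
There is a deterministic algorithm which finds a maximum weight matching and an optimal dual solution in any graph with positive edge weights. On every graph with $m\ge2$ edges and no isolated nodes, if the weights are independent and $w(e)$ is $\phi_e$-smooth, its expected running time is
\[
\OO\Big(\sum_e\phi_e\cdot\log^3 m\Big).
\]
\end{Theorem}

The graph is arbitrary, different edges may have weights of unrelated magnitudes, and the algorithm is told nothing about the distributions. It also finds the maximum weight of a matching with $k$ edges, for every $k$ up to the size of the optimum.

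\begin{Theorem}\label{ClawFree}
Let $G(V,E)$ be a claw-free graph of maximum degree $\Delta$ whose node weights are independent, lie in $[0,1]$ and have densities at most $\phi$. Then the MWSS problem in $G$ can be solved in expected time $\OO(T+\phi|V|\log^3|V|)$, where $T=|E|$ if $G$ is a line graph and $T=\min\{\Delta^3|V|,\ |V|^2+|E|\log|V|\}$ in general.
\end{Theorem}

To our knowledge, a near-linear bound valid for all graphs was not known even for uniform weights. The classical average-case results assume that the graph is complete bipartite \cite{Karp}, or random and unweighted \cite{Motwani,BMST}. The closest earlier work is that of Brunsch, Cornelissen, Manthey, R\"oglin and R\"osner \cite{BCMRR}. They proved that the successive shortest path algorithm for minimum cost flows makes $\OO(\phi mn)$ augmentations in expectation. In a matching problem there are at most $n/2$ augmentations to begin with, and the difficulty is to avoid searching the whole graph for each of them.

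Our algorithm makes the same augmentations as that of Edmonds, in order of decreasing gain, but finds them by divide and conquer on the range of the gains. For an interval of gains, it runs a single search which does not stop when it meets an augmenting path. This search settles the dual variables of most nodes for the whole interval. Blossoms which cannot be expanded during the interval are contracted. An edge survives both operations only if its weight is close to one of a few thresholds determined by the other weights. Hence short intervals give small subproblems.

Several ingredients come from earlier work. The quantity $g_M$ which governs the survival of an edge is a weighted form of the tenacity of Micali and Vazirani \cite{MV}. Cygan, Gabow and Sankowski \cite{CGS} used a similar quantity to recover blossoms. Deleting and contracting along a recursion on time intervals follows Eppstein's offline spanning tree algorithm \cite{Epp}. The threshold argument is that of the isolation lemma \cite{MVV,BV}.

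\section{Notation and Background}

Throughout, $H(N,A)$ is a graph with $m\ge2$ edges and positive edge weights $w$. It may have parallel edges, but has no loops and no isolated nodes. Paths are simple. The length of an interval $I$ is denoted by $|I|$.

Let $M$ be a matching. A node is \emph{exposed} if $M$ does not cover it. The \emph{gain} of an augmenting path $P$ is $w(M\sd P)-w(M)$. An \emph{even path to $v$} is an alternating path $P$ from an exposed node to $v$ with an even number of edges, possibly zero. Its \emph{loss} is $w(M)-w(M\sd P)$. Observe that an even path to $v$ contains the edge of $M$ at $v$, if there is one, and no other edge at $v$.

A single node is a \emph{blossom} and is its own \emph{base}. Let $B_0,\dots,B_{2k}$ ($k\ge1$) be disjoint blossoms. Let $e_i$ be an edge joining $B_i$ to $B_{i+1}$, with indices modulo $2k+1$, such that $e_i\in M$ exactly when $i$ is odd. Then $B=B_0\cup\dots\cup B_{2k}$ is a blossom with the same base as $B_0$. The $B_i$ are its \emph{constituents} and the $e_i$ are its \emph{links}. A blossom $B$ contains $(|B|-1)/2$ edges of $M$.

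\begin{Definition}[Certificate]
A \emph{certificate} for $M$ consists of real numbers $y(v)$ on the nodes, a laminar family $\BB$ of non-singleton blossoms which contains the non-singleton constituents of its members, and numbers $z_B\ge0$ $(B\in\BB)$, such that every edge $uv$ satisfies
\[
y(u)+y(v)+z(uv)\ge w(uv),\qquad\text{where } z(uv)=\sum_{B\in\BB:\ u,v\in B}z_B ,
\]
with equality for the edges of $M$ and for the links of the members of $\BB$.
\end{Definition}

The difference of the two sides is the \emph{slack} of the edge, and an edge with slack zero is \emph{tight}. We do not require the exposed nodes to have equal values of $y$. A \emph{maximal blossom} is a maximal member of $\BB$ or a node lying in no member.

We use the following standard facts about the algorithm of Edmonds \cite{Edm}, which hold for arbitrary real weights. The time bound is due to Galil, Micali and Gabow \cite{GMG}.

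\begin{Theorem}\label{Edmonds}
Let $M$ be a matching with a certificate in a graph with $m$ edges.
\begin{description}
\item[\rm(i)] Suppose that $r$ is the only exposed node. The \emph{search} from $r$ labels some maximal blossoms, and their nodes, as \emph{outer} or \emph{inner}; the node $r$ is always outer. Apart from labelling, it makes steps of three kinds, each of which preserves the certificate conditions:
\begin{itemize}
\item it \emph{shrinks} an odd cycle of maximal blossoms and tight edges into a new outer blossom $B$ with $z_B=0$;
\item it \emph{expands} a maximal inner blossom $B$ with $z_B=0$, that is, removes it from $\BB$;
\item it \emph{adjusts} by some $\eta>0$: the value $y$ falls by $\eta$ on outer nodes and rises by $\eta$ on inner nodes, while $z$ rises by $2\eta$ on maximal outer members of $\BB$ and falls by $2\eta$ on maximal inner ones.
\end{itemize}
At all times, for each outer node $v$ there is an even path from $r$ to $v$ with loss $y(v)-y(r)$. The search can be run until $y(r)$ has fallen to any prescribed value in $\OO(m\log m)$ time.
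\item[\rm(ii)] An alternating path of maximal blossoms and tight edges, joining two blossoms with exposed bases $x_1,x_2$, extends to an augmenting path with gain $y(x_1)+y(x_2)$. After the augmentation the certificate is still valid, and only the bases of blossoms have changed.
\item[\rm(iii)] The edges of $M$ inside a blossom are links, of the blossom or of members of $\BB$ inside it. They are determined by its base and can be recomputed from the base in linear time.
\end{description}
\end{Theorem}

\section{Gains, Distances and Certificates}

Let $W_k$ be the maximum weight of a matching of $H$ with $k$ edges, and put $\gamma_k=W_k-W_{k-1}$. A matching $M$ is \emph{extreme} if $w(M)=W_{|M|}$. It is \emph{$a$-optimal} if it maximizes $w(M)-a|M|$. The first two lemmas are well known.

\begin{Lemma}\label{Extreme}
Augmenting an extreme matching along an augmenting path of maximum gain gives an extreme matching. Moreover, $\gamma_{k+1}\le\gamma_k$.
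\end{Lemma}

\begin{proof}
If $|M'|>|M|$, some component $P$ of $M\sd M'$ is augmenting for $M$, and
\[
w(M)+w(M')=w(M\sd P)+w(M'\sd P).
\]
Take $M$ and $M'$ extreme. If their sizes are $k$ and $k+1$, then $w(M'\sd P)\le W_k$ and hence $w(M\sd P)\ge W_{k+1}$. If their sizes are $k-1$ and $k+1$, then $W_{k-1}+W_{k+1}\le2W_k$.
\end{proof}

\begin{Lemma}\label{Duality}
Let $M$ have a certificate. An augmenting path with ends $x_1,x_2$ has gain at most $y(x_1)+y(x_2)$. An even path from $x$ to $v$ has loss at least $y(v)-y(x)$. If $y\ge0$ and $y$ vanishes on the exposed nodes, then $M$ is a maximum weight matching.
\end{Lemma}

\begin{proof}
Summing the certificate inequalities over a matching $M'$ gives
\[
w(M')\le\sum_{v\text{ covered by }M'}y(v)+\sum_{B\in\BB}z_B\,\frac{|B|-1}2 ,
\]
with equality for $M'=M$. All three statements follow by subtraction.
\end{proof}

\begin{Definition}[Distance, gain of an edge]
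Let $M$ be an extreme matching of $H$. The \emph{distance} $d_M(v)$ is the minimum loss of an even path to $v$, or $+\infty$ if there is none. The \emph{gain of the edge} $uv$ is
\[
g_M(uv)=w(uv)-d_M(u)-d_M(v).
\]
\end{Definition}

Since $M$ is extreme, we have $d_M\ge0$ and hence $g_M\le w$.

\medskip\noindent
\textsl{\small In a path with three edges of weights $4,5,4$, let $M$ consist of the middle edge. The ends of that edge have distance $1$, and every edge has gain $3$, the gain of the augmenting path. The same numbers arise in a triangle with these weights, where no augmenting path exists. Thus an edge can owe a large gain either to an augmenting path or to a blossom.}

\begin{Lemma}\label{Monotone}
Let $M'$ arise from an extreme matching $M$ by an augmentation of maximum gain. Then $d_{M'}(v)\ge d_M(v)$ for every node $v$.
\end{Lemma}

\begin{proof}
If $v$ is exposed in $M$, then $d_M(v)=0$ and the statement is clear. Otherwise let $P$ be an even path to $v$ with respect to $M'$, and let $M''=M'\sd P$. The nodes covered by $M''$ are those covered by $M$, except $v$, together with three nodes exposed in $M$. Hence, with respect to $M$, the set $M\sd M''$ consists of an even path to $v$, an augmenting path and alternating cycles. The cycles do not increase the weight, because $M$ is extreme. The augmenting path has gain at most $w(M')-w(M)$. Therefore $w(M'')\le w(M')-d_M(v)$, so $P$ has loss at least $d_M(v)$.
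\end{proof}

\section{Windows and Sealed Blossoms}

\begin{Definition}[Window tree]
A \emph{window tree} is a binary tree whose vertices are intervals $(b,a]$, called \emph{windows}. The root is $(0,a_0]$ with $a_0\ge\max_e w(e)$. Each internal window $(b,a]$ has an \emph{upper child} $(c,a]$ and a \emph{lower child} $(b,c]$, for some $b<c<a$. If the tree has height $h$, we put $\rho(I)=(h+1)|I|$.
\end{Definition}

The algorithm maintains one matching $M$ of $H$ and one certificate. Initially $M=\emptyset$, $\BB=\emptyset$ and $y\equiv a_0/2$. The call associated with a window makes the augmentations whose gains lie in that window, and it sees only a part of $H$.

\begin{Definition}[Working graph]
A \emph{working graph} $K$ consists of a set $U\subseteq N$, a family of disjoint members of $\BB$ contained in $U$, said to be \emph{sealed}, and a set $F$ of edges with both ends in $U$, such that:
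\begin{description}
\item[\rm(i)] each edge of $M$ and each member of $\BB$ is contained in $U$ or disjoint from $U$;
\item[\rm(ii)] no edge of $F$ lies inside a sealed blossom;
\item[\rm(iii)] each edge of $M$ and each link with both ends in $U$ belongs to $F$ or lies inside a sealed blossom.
\end{description}
\end{Definition}

Suppose that every exposed node $x\in U$ has $y(x)\le\theta/2$. A \emph{search in $K$ from $\theta$} is the following operation. Add a node $r$ with $y(r)=\theta/2$. For each exposed $x\in U$, add a node $x'$ with $y(x')=-y(x)$ and two edges $rx'$ and $x'x$ of weight zero, and regard $x'x$ as matched. We call these nodes and edges \emph{auxiliary}. They satisfy the certificate conditions. Now run the search of Theorem~\ref{Edmonds} from $r$ in the graph formed by $F$, the links inside sealed blossoms and the auxiliary edges. The current value of $2y(r)$ is the \emph{clock}.

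Below, the notation $M$ and $d_M$ and the word ``exposed'' refer to $H$ without the auxiliary part. Since $x'$ has only the neighbours $r$ and $x$, any member of $\BB$ containing $x'$ also contains $r$. For $B\in\BB$, let $Z(B)$ be the sum of $z_{B'}$ over the members $B'\supseteq B$ of $\BB$ which do not contain $r$.

\medskip\noindent
\textbf{Procedure} \textsc{Solve}$(I,K)$, for a window $I=(b,a]$ and a working graph $K$.
\begin{enumerate}
\item Seal every member $B\subseteq U$ of $\BB$ with $Z(B)>\rho(I)$, keeping only the maximal sealed blossoms. Remove from $F$ the edges inside them. These changes to $K$ last until the call returns.
\item If $I$ is a leaf, search in $K$ from $a$. As soon as the clock equals $b$, remove the auxiliary part and return. If before that moment the search is about to shrink a cycle through $r$, remove the auxiliary part, augment along the rest of the cycle, and continue in the same way with a new search from the current clock.
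\item If $I$ is not a leaf, search in $K$ from $a$, shrinking cycles through $r$ like any others. Stop as soon as the clock equals $b$. Let $R_I$ be the set of nodes of $H$ in the maximal blossom containing $r$, and let
\[
F_I=\{uv\in F:\ u,v\in R_I,\ \ y(u)+y(v)<w(uv)\}.
\]
\item For each $B\in\BB$ containing $r$, add $z_B/2$ to $y(v)$ for all $v\in B$ and remove $B$ from $\BB$. Remove the auxiliary part.
\item Let $K_I$ consist of $R_I$, the sealed blossoms in $R_I$, and $F_I$. If $R_I\ne\emptyset$, call \textsc{Solve} with $K_I$ on the upper child of $I$ and then on the lower child.
\end{enumerate}

The algorithm is the call on the root window with $U=N$, $F=A$ and no sealed blossoms. We put $F_I=\emptyset$ if Step~3 is never executed for $I$. The following theorem holds for all weights, and its proof occupies the remainder of the section.

\begin{Theorem}\label{Deterministic}
For every window tree the algorithm has the following properties.
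\begin{description}
\item[\rm(i)] Its $k$-th augmentation has gain $\gamma_k$. It ends with a maximum weight matching and an optimal dual solution.
\item[\rm(ii)] The matching $M$ at the start of the call on $I=(b,a]$ is $a$-optimal, and every $e\in F_I$ satisfies $b<g_M(e)\le a+\rho(I)$.
\item[\rm(iii)] If no leaf makes more than one augmentation, the running time is $\OO((m+\sum_I|F_I|)\log m)$. In any case it exceeds this bound by at most $\OO(m^2\log m)$.
\end{description}
\end{Theorem}

\begin{Lemma}\label{Sealed}
A blossom sealed by a call is not expanded before that call returns.
\end{Lemma}

\begin{proof}
Let $B$ be sealed by the call on $I$. Only adjustments change $Z(B)$, and an adjustment lowers $Z(B)$ by at most the amount by which it lowers the clock. The searches made directly by the call on a window $J$ lower the clock by $|J|$ in total. The descendants of $I$ at any one depth are disjoint subsets of $I$. Hence $Z(B)$ falls by at most $(h+1)|I|=\rho(I)$ and remains positive. A blossom can be expanded only when $Z(B)=0$.
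\end{proof}

\begin{Lemma}\label{Working}
Step~4 preserves the certificate conditions. If $R_I\ne\emptyset$, then $K_I$ is a working graph at the start of both recursive calls, and it has at most $2|F_I|$ nodes after contraction of its sealed blossoms.
\end{Lemma}

\begin{proof}
Removing a blossom $B$ in Step~4 increases or preserves the slack of the edges leaving $B$, and changes no other slack. No matched edge leaves $B$, since its base is $r$. No link of a blossom avoiding $r$ leaves $B$, by laminarity. This proves the first statement.

Let $B^*$ be the maximal blossom containing $r$ at the end of Step~3. For the reasons just given, $R_I$ satisfies condition~(i) of a working graph. Condition~(ii) holds since $F_I\subseteq F$. The last step of the search was an adjustment, so $z_{B^*}>0$. Hence every edge of $F$ inside $B^*$ which is tight at that moment belongs to $F_I$, and this gives condition~(iii). The first recursive call creates links and changes $M$ only within $F_I$ and the links inside sealed blossoms. By Lemma~\ref{Sealed} it expands no sealed blossom. So the conditions still hold for the second call.

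Finally, the links inside $B^*$ form a $2$-edge-connected graph on $B^*$. Thus at least two links leave each sealed blossom in $R_I$, and each node of $R_I$ outside them. Such a set contains at most one exposed node, so at most one of these links is auxiliary. Another one belongs to $F_I$, and the bound on the number of nodes follows.
\end{proof}

The main point is that the recursive calls never violate the inequality of an edge which they cannot see. For $v\in R_I$, let $f_I(v)$ be the value of $y(v)$ at the end of Step~3.

\begin{Lemma}\label{Invariants}
The following statements hold throughout the algorithm.
\begin{description}
\item[\rm(a)] The certificate conditions hold on all of $H$, and on the auxiliary part when it is present.
\item[\rm(b)] When the call on $(b,a]$ starts, all exposed nodes have $y\le a/2$, and those outside $U$ have $y\le b/2$. When it returns, all exposed nodes have $y\le b/2$.
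\item[\rm(c)] Each augmentation has maximum gain in $H$, and its gain equals the clock.
\item[\rm(d)] From the end of Step~3 until the call on $I$ returns, $y(v)\ge f_I(v)$ for all $v\in R_I$.
\end{description}
\end{Lemma}

\begin{proof}
We use induction on the number of elementary steps. The statements hold initially. Observe that (c) and Lemma~\ref{Extreme} imply that $M$ is always extreme.

\medskip\noindent
\emph{Claim (i). Consider a moment of a search with clock $\theta$. Every outer node $v\in N$ satisfies $y(v)\ge\theta/2+d_M(v)$. If \emph{(a)} holds at that moment, then every $v\in N$ satisfies $y(v)\le\theta/2+d_M(v)$.}

\smallskip\noindent
\emph{Proof.} By Theorem~\ref{Edmonds}(i), an outer node $v$ is the end of an even path $(r,x',x,\dots,v)$ with loss $y(v)-\theta/2$. Deleting $r$ and $x'$ leaves an even path of $H$ with the same loss. This gives the first inequality. Conversely, take an even path of $H$ from $x$ to $v$. If $x\in U$, extend it by $x'$ and $r$; by Lemma~\ref{Duality} its loss is at least $y(v)-\theta/2$. If $x\notin U$, its loss is at least $y(v)-y(x)$, and $y(x)\le b/2\le\theta/2$ by (b).

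\noindent\emph{End of Claim (i).}

\medskip
In particular, during a search all exposed nodes have $y\le\theta/2$. Moreover, the nodes of $R_I$ are outer at the end of Step~3. So, if $M_I$ denotes the matching at the start of the call on $I=(b,a]$,
\begin{equation}\label{Floor}
f_I(v)=b/2+d_{M_I}(v)\qquad(v\in R_I).
\end{equation}

We first verify (d). A value $y(v)$ falls only in an adjustment in which $v$ is outer. If this happens in a descendant of $I$, the new clock $\theta$ is at least $b$. By the first part of Claim~(i), Lemma~\ref{Monotone} and (\ref{Floor}), the new value satisfies
\[
y(v)\ge\theta/2+d_M(v)\ge b/2+d_{M_I}(v)=f_I(v).
\]

We next verify (a). Augmentations and Step~4 preserve it, by Theorem~\ref{Edmonds}(ii) and Lemma~\ref{Working}. A step of a search preserves the conditions on the edges being searched, and does not affect the matched edges and links outside $U$. Any other edge $uv$ has been discarded by a call which has not yet returned, say the call on $I$. There are three cases.
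\begin{itemize}
\item The edge was discarded in Step~1. It lies inside a sealed blossom, so its slack does not change.
\item The edge was discarded in Step~3 and has no end in $R_I$. The recursive calls do not change any term of its inequality.
\item The edge was discarded in Step~3 and has an end in $R_I$. Then $y(u)+y(v)\ge w(uv)$ held at the end of Step~3. If both ends are in $R_I$, this is the definition of $F_I$; otherwise it holds because $z(uv)=0$. By (d), neither $y(u)$ nor $y(v)$ is now smaller than it was then.
\end{itemize}

For (c), consider a cycle through $r$ in Step~2, with clock $\theta$. It contains tight edges $x_1x_1'$, $x_1'r$, $rx_2'$ and $x_2'x_2$, none of which lies inside a member of $\BB$. Hence $y(x_1)=y(x_2)=\theta/2$. By Theorem~\ref{Edmonds}(ii), the rest of the cycle gives an augmenting path with gain $\theta$. All exposed nodes have $y\le\theta/2$, so by (a) and Lemma~\ref{Duality} no augmenting path of $H$ has a larger gain.

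Finally, we verify (b). When a search reaches the clock $b$, all exposed nodes have $y\le b/2$. This settles the calls which make no recursive call. In the other calls, the values $z_B$ of the blossoms containing $r$ sum to at most $a-b$. Thus after Step~4 the exposed nodes in $R_I$ have $y\le a/2$, and the others still have $y\le b/2$. The starting condition therefore holds for the upper child $(c,a]$. When that call returns, all exposed nodes have $y\le c/2$, and nothing has changed outside $R_I$. So the starting condition holds for the lower child, and on its return all exposed nodes have $y\le b/2$.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{Deterministic}}

\medskip\noindent
(i) The statement on gains follows from (c) and Lemma~\ref{Extreme}. The values $y$ start positive. They fall only on outer nodes, where they are non-negative by Claim~(i). At the end they vanish on the exposed nodes, by (b). Lemma~\ref{Duality} now applies.

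\medskip\noindent
(ii) The augmentations made before the call on $I$ belong to leaves lying above $a$, so their gains exceed $a$. By (b) and Lemma~\ref{Duality}, no augmenting path for $M$ has gain greater than $a$. Since the $\gamma_k$ do not increase, $M$ is $a$-optimal.

Let $uv\in F_I$. Then $w(uv)>f_I(u)+f_I(v)$, and (\ref{Floor}) gives $g_M(uv)>b$. For the upper bound, use the certificate at the start of the call. By (b) and Lemma~\ref{Duality} we have $d_M\ge y-a/2$, and hence
\[
g_M(uv)\le w(uv)-y(u)-y(v)+a\le a+z(uv).
\]
Either $z(uv)=0$, or $z(uv)=Z(B)$ for the smallest $B\in\BB$ containing $u$ and $v$. Since $uv$ survived Step~1, we have $z(uv)\le\rho(I)$.

\medskip\noindent
(iii) A working graph is stored with its sealed blossoms contracted. This is possible because, by Lemma~\ref{Sealed}, all nodes of a sealed blossom receive the same changes of $y$. The contracted node carries the value $y$ of one of them, and the weights of its edges are shifted so as to preserve the slacks. By Lemma~\ref{Working}, the contracted graph and its blossoms take space $\OO(|F|)$.

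Step~1 takes linear time. Before returning, a call undoes the contractions which it made. For each blossom $B$ that it sealed, it shifts $y$ on $B$, recovers $z_B$ from the tightness of one link of $B$, and recomputes $M$ inside $B$ by Theorem~\ref{Edmonds}(iii). Blossoms sealed by its ancestors stay contracted, so this also takes $\OO(|F|)$ time. The same holds for Step~4, since the blossoms containing $r$ form a chain, and for passing $K_I$ to the recursive calls and back.

Hence, apart from recursion, a call costs $\OO(|F|\log m)$ per search. It makes one search, plus one for each augmentation if it is a leaf. Each set $F_I$ is passed to two calls, and there are at most $m$ augmentations in all. The theorem follows.\qed

\section{Finding a maximum weight matching in expected time $\OO(\phi\,m\log^3m)$}

For the application to claw-free graphs we allow some dependence among the weights.

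\begin{Definition}[Smooth blocks]\label{Blocks}
Let $A$ be partitioned into \emph{blocks} $A_1,\dots,A_p$ of at most three edges each. The weights are \emph{smooth with parameters} $(u_i,\phi_i)$ if the weight vectors of the blocks are independent, $0<w(e)\le u_i$ for $e\in A_i$, and
\[
\Pr\Big[\sum_{e\in A_i}c_e\,w(e)\in X\Big]\le\frac{\phi_i|X|}{u_i}
\]
for every $i$, every non-zero integer vector $c$ and every interval $X$.
\end{Definition}

Taking $X=[0,u_i]$ shows that $\phi_i\ge1$. Let $\Phi=\sum_i\phi_i$, so that $m\le3\Phi$.

\begin{Theorem}\label{Expected}
If the weights are smooth and the numbers $u_i$ are given, the algorithm can be run in expected time $\OO(\Phi\log^3m)$.
\end{Theorem}

\begin{proof}
Let $t_1<\dots<t_q$ be the distinct values among the $u_i$, and let $t_0=0$. Take a balanced window tree with leaves $(t_{j-1},t_j]$, and then bisect each of these leaves recursively to depth $s=\lceil3\log_2m\rceil$. The resulting tree has height $h=\OO(\log m)$ and does not depend on the weights. Its windows are generated only when they are visited.

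\medskip\noindent
\emph{Claim (i). Let $e\in A_i$ and let $I=(b,a]$ be a window. Then $\Pr[e\in F_I]\le 8^3(h+2)\phi_i|I|/u_i$, and this probability is zero if $b\ge u_i$.}

\smallskip\noindent
\emph{Proof.} With probability one, distinct matchings have distinct values of $w(M)-a|M|$. Let $M$ be the unique $a$-optimal matching. By Theorem~\ref{Deterministic}(ii), $e\in F_I$ implies that $g_M(e)$ lies in the fixed interval $(b,a+\rho(I)]$, whose length is $(h+2)|I|$. Since $g_M(e)\le w(e)\le u_i$, this is impossible if $b\ge u_i$.

Fix the weights outside $A_i$. Then $M\setminus A_i$ is determined by $M\cap A_i$: it is the $a$-optimal matching among those avoiding the edges of $A_i$ and the nodes covered by $M\cap A_i$. So there are at most $8$ possibilities for $M$. Given $M$, an end $v$ of $e$ and a set $D\subseteq A_i$, consider the even paths to $v$ which meet $A_i$ exactly in $D$. If there are any, their minimum loss is a constant plus $w(D\cap M)-w(D\setminus M)$. Hence $g_M(e)$, when finite, equals one of at most $8^3$ fixed affine functions of the weights in $A_i$, with integer coefficients.

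If $e\notin M$, no even path to an end of $e$ contains $e$, so the coefficient of $w(e)$ is $1$. If $e\in M$, all such paths contain $e$, so the coefficient is $1-2=-1$. In both cases Definition~\ref{Blocks} applies, and a union bound gives the claim.

\noindent\emph{End of Claim (i).}

\medskip
The windows of a given depth are disjoint. Among those with $b<u_i$, all but at most one are contained in $(0,u_i]$. By Claim~(i), the expected number of them with $e\in F_I$ is $\OO(h\phi_i)$. Summing over depths and edges, we obtain
\begin{equation}\label{Sizes}
\mathbb{E}\sum_I|F_I|=\OO(h^2\Phi).
\end{equation}

\noindent
\emph{Claim (ii). The probability that some leaf makes more than one augmentation is $\OO(\Phi/m^2)$.}

\smallskip\noindent
\emph{Proof.} Let $M_k$ be the matching after $k$ augmentations. Suppose that augmentations $k$ and $k+1$ belong to one leaf, contained in $(t_{j-1},t_j]$. Let $e\in A_i$ be an edge of $M_{k+1}$ covering a node which is exposed in $M_k$. Then $e\notin M_k\cup M_{k-1}$. Since $M_{k+1}\setminus\{e\}$ has $k$ edges, we have $w(e)\ge\gamma_{k+1}>t_{j-1}$, and so $u_i\ge t_j$. Hence
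\[
2W_k-W_{k-1}-W_{k+1}=\gamma_k-\gamma_{k+1}\in[0,2^{-s}u_i].
\]
Fix $k$, $e$ and the weights outside $A_i$. Each $W_l$ is the sum of $w(M_l\cap A_i)$ and a constant depending only on $l$ and $M_l\cap A_i$. So the left-hand side is one of at most $8^3$ fixed affine functions with integer coefficients, in which $w(e)$ has coefficient $-1$. The event therefore has probability at most $8^3\phi_i2^{-s}$. The claim follows by summing over $e$ and over $k\le m$.

\noindent\emph{End of Claim (ii).}

\medskip
By Theorem~\ref{Deterministic}(iii), (\ref{Sizes}) and Claim~(ii), the expected running time is
\[
\OO\big((m+h^2\Phi)\log m+(\Phi/m^2)\,m^2\log m\big)=\OO(\Phi\log^3m).\qedhere
\]
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{Main}}

\medskip\noindent
Let each edge be a block, and give the algorithm of Theorem~\ref{Expected} the bound $u'_e$ equal to the least power of two which is at least $w(e)$. The output is correct by Theorem~\ref{Deterministic}(i).

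Suppose that $w(e)$ lies in $[0,u_e]$ with density at most $\phi_e/u_e$, and condition on all the numbers $u'_e$. The weights remain independent. If $u'_e=t$, and this event has probability $p_t>0$, then $w(e)$ has conditional density at most $\phi_e/(u_ep_t)$. So the weights are smooth with parameters $(t,\phi'_e)$, where $\phi'_e=t\phi_e/(u_ep_t)$. Only powers of two $t<2u_e$ occur, and hence
\[
\mathbb{E}\,\phi'_e=\sum_t \frac{t\,\phi_e}{u_e}\le4\phi_e .
\]
The bound of Theorem~\ref{Expected} is linear in the $\phi'_e$, so the result follows by taking expectations.\qed

\medskip
The theorem also covers perfect matchings whenever short augmenting paths are available.

\begin{Corollary}
Suppose that every matching of $H$ which is not of maximum cardinality has an augmenting path with at most $L$ edges, where $L$ is given. Let the edges have independent costs in $[0,1]$ with densities at most $\phi$. Then a maximum cardinality matching of minimum cost can be found in expected time $\OO(\phi Lm\log^3m)$.
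\end{Corollary}

\begin{proof}
Give each edge the weight $L+1$ minus its cost. These weights are $(L+1)\phi$-smooth. Every augmenting path with at most $L$ edges has positive gain. So a maximum weight matching has maximum cardinality and, subject to this, minimum cost.
\end{proof}

For instance, $L=\OO(\log n)$ holds with high probability in random graphs whose average degree exceeds a sufficiently large constant \cite{BMST}.

\section{Strips and Claw-free Graphs}

The reduction of the MWSS problem to matching replaces pieces of the graph by gadgets, as in \cite{FOS}. The edge weights of a gadget are dependent, and they may satisfy linear relations with positive probability. We choose the gadgets so that no such relation remains.

\begin{Definition}[Strip partition]
A \emph{strip partition} of $G(V,E)$ is a partition of $V$ together with a family $\QQ$ of cliques, such that each edge between different parts lies in a clique of $\QQ$, and each part $C$ meets at most two cliques of $\QQ$. Let $\QQ_C$ be the set of cliques which meet $C$. For $J\subseteq\QQ_C$, the \emph{local optimum} $S_J$ is a maximum weight stable set contained in $C$ and avoiding the cliques in $\QQ_C\setminus J$.
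\end{Definition}

\begin{Theorem}\label{Strips}
Fix a strip partition of $G$. Let the node weights be independent, in $[0,1]$, with densities at most $\phi$. Given the local optima, a maximum weight stable set of $G$ can be found in expected time $\OO(\phi|V|\log^3|V|)$.
\end{Theorem}

\begin{proof}
If the sets $J_C\subseteq\QQ_C$ are pairwise disjoint, then the union of the local optima $S_{J_C}$ is stable. Conversely, for a stable set $S$ let $J_C$ consist of the cliques meeting $S\cap C$. These sets are pairwise disjoint and $w(S\cap C)\le w(S_{J_C})$. So the problem is to choose disjoint sets $J_C$ maximizing $\sum_C w(S_{J_C})$.

For a fixed part $C$, put $\omega_J=w(S_J)-w(S_\emptyset)$. We have $0\le\omega_J\le2$, since deleting at most two nodes from $S_J$ gives a set avoiding all cliques of $\QQ_C$. Construct $H$ with one node for each clique of $\QQ$ and the following block of edges for each part $C$ with $\QQ_C\neq\emptyset$.
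\begin{itemize}
\item If $\QQ_C=\{P\}$, add a pendant edge at $P$ with weight $\omega_P$.
\item If $\QQ_C=\{P,Q\}$ and $\omega_{PQ}=\omega_P+\omega_Q$, add pendant edges at $P$ and $Q$ with weights $\omega_P$ and $\omega_Q$.
\item Otherwise add a new node $v_C$ and the edges $Pv_C$, $Qv_C$, $PQ$, with weights $\omega_P$, $\omega_Q$, $\omega_{PQ}$.
\end{itemize}
Then delete the edge associated with $J$ whenever $\omega_J=\omega_{J'}$ for a proper subset $J'$ of $J$, and delete the isolated nodes. A matching of $H$ defines disjoint sets $J_C$, and its weight is $\sum_C\omega_{J_C}$. Conversely, replace each $J_C$ of an optimal choice by a minimal subset of the same value. The resulting choice is defined by a matching. Thus a maximum weight matching of $H$ solves the problem.

Call the \emph{shape} of a block the case above which applies, together with the set of surviving edges. There are $\OO(1)$ shapes.

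\medskip\noindent
\emph{Claim. Fix a part $C$, a shape, a non-zero integer vector $c$ indexed by its surviving edges, and an interval $X$. The probability that this shape occurs and $\sum_Jc_J\omega_J\in X$ is at most $16\phi|C||X|$.}

\smallskip\noindent
\emph{Proof.} Suppose that the shape occurs. Let $\chi_J$ be the incidence vector of $S_J$, and let $\xi=\sum_Jc_J(\chi_J-\chi_\emptyset)$, where $c_J=0$ for absent edges. We show that $\xi\ne0$. If the edge of $J$ survives, then $S_J$ has exactly one node in each clique of $J$ and none in the other cliques. If $\QQ_C=\{P\}$, the entries of $\xi$ on $P$ therefore sum to $c_P\ne0$. If $\QQ_C=\{P,Q\}$ and $\xi=0$, summing over $P$ and over $Q$ gives $c_P=c_Q=-c_{PQ}$. Then all three edges are present, while $\xi=0$ implies $\omega_{PQ}=\omega_P+\omega_Q$. This contradicts the construction.

So $\xi_v\ne0$ for some $v\in C$. Fix $v$ and the weights of all other nodes. Each $w(S_J)$ is a constant if $v\notin S_J$, and is $w(v)$ plus another constant if $v\in S_J$. Hence $\sum_Jc_J\omega_J$ is one of at most $16$ fixed affine functions of $w(v)$, and its slope $\xi_v$ is a non-zero integer. Each such function lies in $X$ with probability at most $\phi|X|$. Summing over $v$ gives the claim.

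\noindent\emph{End of Claim.}

\medskip
Now condition on all the shapes. This fixes $H$, which has at most $3|V|$ edges, and the blocks remain independent. If the shape of $C$ has probability $p$, the claim shows that its block is smooth with parameters $(2,\,32\phi|C|/p)$. The expectation of the second parameter is $\OO(\phi|C|)$. The result follows from Theorem~\ref{Expected}.
\end{proof}

A \emph{claw} is an induced $K_{1,3}$. A \emph{net} is an induced subgraph consisting of a triangle with one pendant edge at each node. We need the following form of the decomposition in \cite[Sections 4--6]{NS}.

\begin{Theorem}[Nobili and Sassano]\label{Decomposition}
Let $G(V,E)$ be a connected claw-free graph with stability number at least four. In $\OO(|V|^2)$ time one can find a family $\QQ$ of cliques, each partitioned into \emph{spikes}, with the following properties.
\begin{description}
\item[\rm(i)] Distinct spikes are disjoint, and no node lies in three cliques of $\QQ$. A node lying in two cliques of $\QQ$ has all its neighbours in their union.
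\item[\rm(ii)] Let $G'$ arise from $G$ by deleting the edges between different spikes of the same clique. Each component of $G'$ contains at most two spikes, is claw-free, and is net-free or has stability number at most three.
\end{description}
\end{Theorem}

\noindent\textbf{Proof of Theorem~\ref{ClawFree}}

\medskip\noindent
If $G$ is a line graph, its root graph can be found in linear time \cite{Rou}, and Theorem~\ref{Main} applies. In general we may assume that $G$ is connected. Whether its stability number is at most three can be tested in $\OO(|E|)$ time, and in that case the problem can be solved in $\OO(|E|\log|V|)$ time \cite{NS17}. Such a graph has at most $3(\Delta+1)$ nodes, so this is within both bounds for $T$.

Otherwise apply Theorem~\ref{Decomposition}, which does not use the weights. By (i), a spike lying in two cliques of $\QQ$ is a whole component of $G'$ and meets no third clique. By (ii), every other component meets at most two cliques. So the components of $G'$, together with $\QQ$, form a strip partition. On a part, $G$ and $G'$ differ only if the part has two spikes in the same clique, and then every stable set of $G$ avoids one of them. Hence each local optimum is obtained from at most two MWSS problems in induced subgraphs of a component of $G'$.

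By \cite{NS16} and \cite{NS17}, these problems take $\OO(|V|\sqrt{|E|}+|E|\log|V|)$ time in total. With Theorem~\ref{Strips}, this gives the bound with $T=|V|^2+|E|\log|V|$.

For the other bound, observe that the construction in \cite{NS} is local. It starts from a stable set found in $\OO(|E|)$ time. Its candidate cliques are those covering the closed neighbourhood of a node of that set, and certain components of a subgraph of $G$. Each node lies in at most four candidates. A candidate is tested by checking, at each of its nodes, whether the neighbours outside it form a clique. An intersecting pair of candidates is tested by reading the neighbours of their common nodes. The spikes are found by checking, for each edge, whether its ends lie in the same cliques and whether their common neighbours form a clique, and then taking connected components. Done directly, all of this costs $\OO(\Delta^2)$ per node and per edge, that is, $\OO(\Delta^3|V|)$.

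The components of $G'$ with stability number at most three are handled as above. In a connected graph with no claw and no net, each layer of a breadth-first search has stability number at most two \cite{PS}, and so has at most $2(\Delta+1)$ nodes. Dynamic programming over the stable subsets of consecutive layers $L_i,L_{i+1}$ costs $\OO(|L_i|^2|L_{i+1}|^2)=\OO(\Delta^3|L_i|)$, also when some nodes are forbidden. Thus all local optima are found in $\OO(\Delta^3|V|)$ time, and Theorem~\ref{Strips} completes the proof.\qed

\section{Conclusion}

Theorem~\ref{Main} shows that, on every graph, the exact weighted matching problem takes near-linear expected time once the weights carry an inverse polylogarithmic amount of relative noise. The algorithm uses only the search of Edmonds, applied to smaller and smaller graphs. By Theorem~\ref{Strips}, the matching step which dominates the algorithm of \cite{NS} also takes near-linear expected time when the node weights of a claw-free graph are perturbed.

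Two things are not proved here. First, we do not obtain a near-linear bound for the worst case. Our bound is linear in $\phi$, and replacing $\phi$ by $\phi^{o(1)}$ would give an almost-linear randomized algorithm for all polynomially bounded integer weights. Second, for claw-free graphs of large degree which are not line graphs, Theorem~\ref{ClawFree} still pays for the decomposition and the local optima. Any faster method for those two tasks carries over directly through Theorem~\ref{Strips}.

\begin{thebibliography}{99}\small

\bibitem{BMST} Bast, H., Mehlhorn, K., Sch\"afer, G., Tamaki, H.: Matching algorithms are fast in sparse random graphs. Theory Comput. Syst. \textbf{39} (2006)

\bibitem{BV} Beier, R., V\"ocking, B.: Typical properties of winners and losers in discrete optimization. SIAM J. Comput. \textbf{35} (2006)

\bibitem{BCMRR} Brunsch, T., Cornelissen, K., Manthey, B., R\"oglin, H., R\"osner, C.: Smoothed analysis of the successive shortest path algorithm. SIAM J. Comput. \textbf{44} (2015)

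\bibitem{Chen} Chen, L., Kyng, R., Liu, Y.P., Peng, R., Probst Gutenberg, M., Sachdeva, S.: Maximum flow and minimum-cost flow in almost-linear time. In: FOCS (2022)

\bibitem{CGS} Cygan, M., Gabow, H.N., Sankowski, P.: Algorithmic applications of Baur--Strassen's theorem: shortest cycles, diameter, and matchings. J. ACM \textbf{62} (2015)

\bibitem{DP} Duan, R., Pettie, S.: Linear-time approximation for maximum weight matching. J. ACM \textbf{61} (2014)

\bibitem{DPS} Duan, R., Pettie, S., Su, H.-H.: Scaling algorithms for weighted matching in general graphs. ACM Trans. Algorithms \textbf{14} (2018)

\bibitem{Edm} Edmonds, J.: Maximum matching and a polyhedron with $0,1$-vertices. J. Res. Nat. Bur. Standards \textbf{69B} (1965)

\bibitem{Epp} Eppstein, D.: Offline algorithms for dynamic minimum spanning tree problems. J. Algorithms \textbf{17} (1994)

\bibitem{FOS} Faenza, Y., Oriolo, G., Stauffer, G.: Solving the weighted stable set problem in claw-free graphs via decomposition. J. ACM \textbf{61} (2014)

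\bibitem{Gabow} Gabow, H.N.: Data structures for weighted matching and nearest common ancestors with linking. In: SODA (1990)

\bibitem{GT} Gabow, H.N., Tarjan, R.E.: Faster scaling algorithms for general graph-matching problems. J. ACM \textbf{38} (1991)

\bibitem{GMG} Galil, Z., Micali, S., Gabow, H.N.: An $O(EV\log V)$ algorithm for finding a maximal weighted matching in general graphs. SIAM J. Comput. \textbf{15} (1986)

\bibitem{Karp} Karp, R.M.: An algorithm to solve the $m\times n$ assignment problem in expected time $O(mn\log n)$. Networks \textbf{10} (1980)

\bibitem{LLZ} Li, G.Z., Li, J., Zhang, J.: Maximum cardinality matching in $n^{2+o(1)}$ time. arXiv:2610.40591 (2026)

\bibitem{MV} Micali, S., Vazirani, V.V.: An $O(\sqrt{|V|}\,|E|)$ algorithm for finding maximum matching in general graphs. In: FOCS (1980)

\bibitem{Minty} Minty, G.J.: On maximal independent sets of vertices in claw-free graphs. J. Comb. Theory, Ser. B \textbf{28} (1980)

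\bibitem{Motwani} Motwani, R.: Average-case analysis of algorithms for matchings and related problems. J. ACM \textbf{41} (1994)

\bibitem{MVV} Mulmuley, K., Vazirani, U.V., Vazirani, V.V.: Matching is as easy as matrix inversion. Combinatorica \textbf{7} (1987)

\bibitem{NT} Nakamura, D., Tamura, A.: A revision of Minty's algorithm for finding a maximum weight stable set of a claw-free graph. J. Oper. Res. Soc. Japan \textbf{44} (2001)

\bibitem{NS} Nobili, P., Sassano, A.: An $O(n^2\log n)$ algorithm for the weighted stable set problem in claw-free graphs. arXiv:1501.05775 (2015)

\bibitem{NS16} Nobili, P., Sassano, A.: An $O(n\sqrt m)$ algorithm for the weighted stable set problem in \{claw, net\}-free graphs with $\alpha(G)\ge4$. Discrete Optim. \textbf{19} (2016)

\bibitem{NS17} Nobili, P., Sassano, A.: An $O(m\log n)$ algorithm for the weighted stable set problem in claw-free graphs with $\alpha(G)\le3$. Math. Program. \textbf{164} (2017)

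\bibitem{OAI} OpenAI: Almost-linear-time maximum-cardinality matching in general graphs. Preprint, github.com/openai/math (2026)

\bibitem{PS} Pulleyblank, W.R., Shepherd, F.B.: Formulations for the stable set polytope of a claw-free graph. In: IPCO (1993)

\bibitem{Rou} Roussopoulos, N.D.: A $\max\{m,n\}$ algorithm for determining the graph $H$ from its line graph $G$. Inf. Process. Lett. \textbf{2} (1973)

\bibitem{Sbihi} Sbihi, N.: Algorithme de recherche d'un stable de cardinalit\'e maximum dans un graphe sans \'etoile. Discrete Math. \textbf{29} (1980)

\bibitem{ST} Spielman, D.A., Teng, S.-H.: Smoothed analysis of algorithms: why the simplex algorithm usually takes polynomial time. J. ACM \textbf{51} (2004)

\end{thebibliography}
\end{document}
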